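\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,bm,booktabs,enumitem}
\usepackage[round]{natbib}

\newcommand{\E}{\mathsf{E}}
\newcommand{\p}{\mathsf{P}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\gam}{\bm\gamma}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mbf}{\mathbf}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\opt}{opt}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title{Covariance scanning for optimal testing of halfspaces\\ under log-concave designs}
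\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many labels are needed to decide whether a binary response is a halfspace of $p$ regressors or is $\epsilon$-far from every halfspace. Tests that use fewer labels than it takes to fit the halfspace are known for Gaussian, rotation-invariant and hypercube designs. We show that such tests exist for every known log-concave design. From random examples, the optimal sample size is of order $\sqrt p/\epsilon^2$ for each of these designs, once $p$ exceeds a fixed power of $1/\epsilon$. If the regressors may be chosen, a number of queries polynomial in $\log(p)$ and $1/\epsilon$ is enough. The test uses only the mean of the response and two scans of its covariance with the regressors, one of maximum type and one quadratic. Its analysis rests on a structural result: the errors in Stein's lemma, taken over all directions, form a set of polylogarithmic Gaussian width. The same scans estimate the best attainable logistic loss from order $\sqrt p$ examples. When the design is unknown, no exponent of $p$ below one suffices for all $\epsilon$.
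\end{abstract}

\section{Introduction}

Halfspaces are the basic model of binary classification, and the cost of fitting them is well understood. Even under favourable designs, and even if the learner selects the points to be labelled, the number of labels grows linearly with the dimension $p$ (e.g.\ \citealp{BL13}). Property testing \citep{GGR98} asks whether the \emph{existence} of a good fit can be decided at a lower cost.

For a few designs, it can. \citet{MORS10} test halfspaces with a number of queries free of $p$ when the design is Gaussian or uniform on the hypercube. For random Gaussian examples and fixed accuracy, \citet{BBBY12} give a test with $O(\sqrt{p\log p})$ examples and a lower bound of order $\sqrt{p/\log p}$. \citet{Har19} covers all rotation-invariant designs with $\sqrt p\,\epsilon^{-7}$ examples, up to logarithms. \citet{KV18} estimate the error of the best halfspace in a Gaussian logistic model from $O(\sqrt p)$ examples, and name non-Gaussian designs, unbalanced classes and losses other than the squared loss as open directions. At the other extreme, a test that works for all designs needs nearly $p$ labels \citep{BFH21,CP22}.

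Between these extremes lie the log-concave designs, a standard setting for learning halfspaces. To the best of our knowledge, it has been open whether $o(p)$ labels suffice for testing under a general log-concave design, with or without queries. The obstacle is the lack of symmetry. Under rotation invariance, all halfspaces with a given mean have the same value of $|\E(\x Y)|_2$, and one checks whether the data attain it. For the uniform design on $[-\sqrt3,\sqrt3]^p$, however, the squared norm is $3/4$ for $\sign(x_1)$ and tends to $2/\pi$ for $\sign(\sum_i x_i)$. Flipping about $4\%$ of the labels of the first halfspace makes it look like the second. On the hypercube, \citet{MORS10} resolve this by treating the few influential coordinates separately, but a general log-concave law has no distinguished coordinates.

We settle the question under the following model. The observations $(Y_t,\x_t)$, $t\in[n]:=\{1,\dots,n\}$, are independent copies of
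\begin{equation}\label{eq:model}
(Y,\x)\in\{-1,1\}\times\R^p,\qquad \x\sim\mu,\qquad \E(\x)=\mbf 0,\qquad \Cov(\x)=\mbf I,
\end{equation}
where $\mu$ has a log-concave density and the law of $Y$ given $\x$ is arbitrary. Unless stated otherwise $\mu$ is known, so the normalisation is achieved by an affine map. Let $\mathcal H$ be the class of halfspaces $\sign(\w^\top\x-\theta)$, constants included, and write
\[
\opt=\inf_{h\in\mathcal H}\p\{Y\ne h(\x)\}.
\]
We test the hypothesis that $Y=h(\x)$ almost surely for some $h\in\mathcal H$ against $\opt\ge\epsilon$.

Our starting point is the covariance scanning of \citet{CL25}. They detect a change in a linear model without estimating its coefficients, by examining the sample covariance between the response and the regressors in two ways. A maximum scan, which goes back to \citet{CKL24}, finds sparse signals at a cost logarithmic in $p$. A centred quadratic scan finds dense signals at a cost of order $\sqrt p$. We show that a suitable pair of such scans also recognises halfspaces. Here the two are needed together: the first accounts for the non-Gaussian features of the design, and the second for the rest. Our results, collected in Table~\ref{tab:rates}, are as follows.

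\begin{table}[t]
\centering
\caption{Number of labels needed to test halfspaces under a log-concave design, with $L=\log(ep)$. The first lower bound holds for $p^{-1/12}\le\epsilon\le\epsilon_0$. The last holds for any $\nu\in(0,1)$ and a small enough $\epsilon$ depending on $\nu$. For fixed $\epsilon$, fitting the halfspace takes order $p$ labels in each row.}
\label{tab:rates}
\medskip
\begin{tabular}{lll}
\toprule
Setting & Lower bound & Upper bound\\
\midrule
Examples, $\mu$ known & $\sqrt p/\epsilon^2$ (Theorem~\ref{thm:lb}) & $\sqrt p/\epsilon^2+L^7/\epsilon^{12}$ (Theorem~\ref{thm:test})\\
Queries, $\mu$ known & -- & $L^7/\epsilon^{12}$ (Theorem~\ref{thm:query})\\
Examples, $\mu$ unknown & $p^{1-\nu}$ (Theorem~\ref{thm:unknown}) & --\\
\bottomrule
\end{tabular}
\end{table}

\begin{enumerate}[label=(\roman*)]
\item \emph{A lower bound for every design.} No log-concave design allows testing with fewer than order $\sqrt p/\epsilon^2$ examples, and knowledge of the design is necessary for attaining this order. See Section~\ref{sec:lower}.

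\item \emph{A coordinate-free notion of sparsity.} Stein's lemma holds for every log-concave design up to an error that lies in a fixed set of Gaussian width $O(\log^{5/2}(ep))$. This set takes the place of the influential coordinates. See Section~\ref{sec:max}.

\item \emph{An optimal test.} The two scans together test halfspaces with order $\sqrt p/\epsilon^2$ examples whenever $\epsilon\ge p^{-1/21}$. See Section~\ref{sec:test}.

\item \emph{Polylogarithmic query complexity.} With non-adaptive queries, the dependence on the dimension drops to $\log^7(ep)$. See Section~\ref{sec:query}.

\item \emph{Estimation of learnability.} The scans estimate the best logistic loss for arbitrary labels, and the best classification error in a logistic model with intercept. See Section~\ref{sec:est}.
\end{enumerate}

The proofs, and the published results on which they rely, are given in the Appendix.

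\paragraph{Notations.}
We write $|\cdot|_2$ and $|\cdot|_\infty$ for vector norms, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\|\cdot\|_2$ and $\|\cdot\|_\infty$ for the $L^2(\mu)$ and supremum norms of functions. Throughout, $L=\log(ep)$ and $\g\sim\mathcal N_p(\mbf 0,\mbf I)$. The letters $c,C$ stand for positive universal constants that may change between lines, $a\lesssim b$ means $a\le Cb$, and $a\vee b=\max(a,b)$. We set $\alpha=\E(Y)$ and $\gam=\E(\x Y)$, and write $\alpha_h,\gam_h$ for these moments when $Y=h(\x)$.

\section{Minimax lower bounds}\label{sec:lower}

\subsection{Known design}

Let $\mathcal P_0(\mu)$ and $\mathcal P_\epsilon(\mu)$ be the sets of laws in \eqref{eq:model} that satisfy the hypothesis and the alternative, respectively. The minimax risk is
\[
\mathrm{Risk}_n(\mu,\epsilon)=\inf_\psi\Bigl\{\sup_{\p\in\mathcal P_0(\mu)}\E_\p(\psi)+\sup_{\p\in\mathcal P_\epsilon(\mu)}\E_\p(1-\psi)\Bigr\},
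\]
where $\psi$ ranges over the $[0,1]$-valued functions of $n$ observations.

\begin{thm}\label{thm:lb}
There are universal constants $c,\epsilon_0>0$ such that, for every design $\mu$ in \eqref{eq:model} and every $\epsilon\in[p^{-1/12},\epsilon_0]$, we have $\mathrm{Risk}_n(\mu,\epsilon)\ge3/4$ whenever $n\le c\sqrt p/\epsilon^2$.
\end{thm}

Like \citet{BBBY12}, we draw the normal vector of the halfspace from a Gaussian prior and condition on the regressors. The dependence on $\epsilon$ comes from comparing the halfspace with a slightly blurred copy of itself.

\subsection{Unknown design}

The test of \citet{Har19} needs to know only that the design is rotation invariant. Log-concavity alone is not enough, even when the covariance is known. Let $\mathrm{Risk}_n(\epsilon)$ be the risk obtained when both suprema also range over all designs $\mu$ in \eqref{eq:model}.

\begin{thm}\label{thm:unknown}
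For every $\nu\in(0,1)$ there is an $\epsilon>0$ such that $\mathrm{Risk}_n(\epsilon)\to1$ as $p\to\infty$ with $n\le p^{1-\nu}$.
\end{thm}

The proof uses the hidden-direction construction of \citet{DKS17}. For the related cost of an unknown covariance in linear regression, see \citet{VG18}, \citet{KV18} and \citet{Lu26}.

\begin{rem}\label{rem:det}
In property testing, $Y$ is usually a deterministic function of $\x$. Our upper bounds cover this case, and both lower bounds remain valid under this restriction; see Appendix~\ref{app:det}.
\end{rem}

\section{Upper bounds}\label{sec:upper}

By a theorem of \citet{Cho61}, a halfspace is determined by $(\alpha_h,\gam_h)$. Estimating $\gam$ in Euclidean norm takes order $p$ observations, so we look for cheaper summaries of it. We write
\[
\wh\alpha=\frac1n\sum_{t=1}^nY_t,\qquad \wh\gam=\frac1n\sum_{t=1}^n\x_tY_t .
\]

\subsection{Maximum scan}\label{sec:max}

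For $\w\in\R^p$ and $\phi\in C^2(\R)$ with bounded second derivative, define the \emph{Stein residual}
\begin{equation}\label{eq:res}
\mbf r(\w,\phi)=\E[\phi(\w^\top\x)\x]-\E[\phi'(\w^\top\x)]\,\w .
\end{equation}
We scan a vector against all such residuals through the semi-norm
\[
|\mbf v|_\cR=\sup_{\mbf r\in\cR}|\mbf v^\top\mbf r|,\qquad
\cR=\{\mbf r(\w,\phi):\ |\w|_2\le1,\ \|\phi''\|_\infty\le1\},
\]
which depends only on $\mu$. Rescaling $\phi$ shows that, for all $\mbf v$, $\w$ and $\phi$,
\begin{equation}\label{eq:scale}
|\mbf v^\top\mbf r(\w,\phi)|\le|\w|_2^2\,\|\phi''\|_\infty\,|\mbf v|_\cR .
\end{equation}

For the Gaussian design, $\cR=\{\mbf 0\}$ by Stein's lemma. For a design with independent coordinates, a Taylor expansion in $w_ix_i$ bounds the $i$th entry of a residual in $\cR$ by $Cw_i^2$. In that case $|\mbf v|_\cR\lesssim|\mbf v|_\infty$, and the $\ell_\infty$-scan of \citet{CL25} can be used as it stands. The next theorem shows that $\cR$ is almost as small in general.

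\begin{thm}\label{thm:width}
For every design in \eqref{eq:model}, we have $\E|\g|_\cR\lesssim L^{5/2}$. Moreover, for any law of $Y$ given $\x$,
\[
\E|\wh\gam-\gam|_\cR\lesssim L^{7/2}/\sqrt n .
\]
\end{thm}

For comparison, the Euclidean unit ball has Gaussian width of order $\sqrt p$. The proof writes a residual, up to a negligible term, as a bilinear function of $\w$ and $\phi'(\w^\top\x)$. The width is then bounded by the norm of a Gaussian series of matrices.

The semi-norm also controls how the law of $\w^\top\x$ depends on the direction.

\begin{lem}\label{lem:inv}
If $|\w|_2=|\w'|_2$ and $b\in C^3(\R)$ has a bounded third derivative, then
\[
\bigl|\E\,b(\w'^\top\x)-\E\,b(\w^\top\x)\bigr|\le\|b'''\|_\infty\,|\w|_2^2\,|\w'-\w|_\cR .
\]
\end{lem}

\begin{rem}
It is known that \emph{most} directions behave as they would for a Gaussian vector \citep{HL93,Kla07}. A test must also handle the exceptional directions, and Theorem~\ref{thm:width} and Lemma~\ref{lem:inv} cover all of them. The proof uses a truncated Stein kernel; see \citet{CFP19} for Stein kernels under a Poincar\'e inequality. Bounding a third-order tensor through the variance of quadratic forms is a device from \citet{Eld13}, and measuring a set of gradients by its Gaussian width is in the spirit of \citet{Eld18}.
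\end{rem}

\subsection{Quadratic scan}\label{sec:quad}

The term proportional to $\w$ in \eqref{eq:res} may be invisible to the maximum scan. To measure it, we use the statistic of \citet{CL25} without a split point. With $\mbf X=[\x_1,\dots,\x_n]^\top$, $\mbf Y=(Y_1,\dots,Y_n)^\top$ and $n\ge2$, let
\[
\wh Q=\frac{\mbf Y^\top\bigl(\mbf X\mbf X^\top-n^{-1}\tr(\mbf X\mbf X^\top)\mbf I\bigr)\mbf Y}{n(n-1)}
=\frac{1}{n(n-1)}\sum_{s\ne t}Y_sY_t\,\x_s^\top\x_t .
\]
The centring is due to \citet{Dic14} and \citet{VG18}, and the second form is the statistic used by \citet{BBBY12}. By Bessel's inequality $|\gam|_2\le1$, and $\E(\x_1^\top\x_2)^2=p$. The variance formula for $U$-statistics therefore gives
\begin{equation}\label{eq:Q}
\E(\wh Q)=|\gam|_2^2,\qquad \Var(\wh Q)\le\frac4n+\frac{4p}{n^2}.
\end{equation}

\subsection{Optimal testing}\label{sec:test}

The two scans leave $\gam$ far from determined. Nevertheless, a response that agrees with a halfspace on both scans is close to a halfspace, possibly a very different one.

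\begin{prop}\label{prop:rigid}
There is a universal constant $C_*\ge1$ with the following property. If $\delta\in(0,1/4]$ and some $h\in\mathcal H$ satisfies
\[
|\alpha-\alpha_h|\vee|\gam-\gam_h|_\cR\le\delta^3
\quad\text{and}\quad
\bigl||\gam|_2^2-|\gam_h|_2^2\bigr|\le\delta,
\]
then $\opt\le C_*\sqrt\delta$.
\end{prop}

In the main case of the proof, the new halfspace is obtained by reflecting the normal vector of $h$ in the hyperplane orthogonal to $\gam-\gam_h$. This reflection need not preserve $\mu$. By Lemma~\ref{lem:inv}, however, it nearly preserves the law of the one linear form that matters.

Given $\epsilon\in(0,1)$, set $\delta=\epsilon^2/(2C_*)^2$. The test accepts if and only if some $h\in\mathcal H$ satisfies
\begin{equation}\label{eq:test}
|\wh\alpha-\alpha_h|\vee|\wh\gam-\gam_h|_\cR<\delta^3/2
\quad\text{and}\quad
\bigl|\wh Q-|\gam_h|_2^2\bigr|<\delta/2 .
\end{equation}

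\begin{thm}\label{thm:test}
There is a universal constant $C$ such that, for every design in \eqref{eq:model} and every $\epsilon\in(0,1)$, both error probabilities of the test \eqref{eq:test} are at most $1/10$ provided that
\[
n\ge C\Bigl(\frac{\sqrt p}{\epsilon^2}+\frac{L^7}{\epsilon^{12}}\Bigr).
\]
\end{thm}

For $p^{-1/21}\le\epsilon\le\epsilon_0$, the second term is at most a constant multiple of the first. In this range, Theorems~\ref{thm:lb} and~\ref{thm:test} show that the optimal sample size is $\sqrt p/\epsilon^2$ up to universal constants, for each log-concave design. We have not optimised the second term and make no claim of optimality for smaller $\epsilon$.

\section{Queries, estimation of learnability and computational complexity}\label{sec:further}

\subsection{Testing with queries}\label{sec:query}

Suppose now that the tester chooses the points and receives their labels, drawn independently from the law of $Y$ given $\x$. Only the quadratic scan needs $\sqrt p$ observations, so it is enough to find another estimator of $|\gam|_2^2$. \citet{MORS10} use weakly correlated pairs of points for this purpose. For a log-concave design, we obtain such pairs from the stochastic localisation of \citet{Eld13}.

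Fix $s>0$. Draw $\x\sim\mu$ and put $\mbf y=s\x+\sqrt s\,\g$ with $\g$ independent of $\x$. Given $\mbf y$, draw a fresh point $\x'$ from the conditional law of $\x$. Finally, draw an independent $\x''\sim\mu$. Let $Y,Y',Y''$ be the labels of the three points.

\begin{prop}\label{prop:pair}
For $0<s\le c/L^2$, we have $\bigl|s^{-1}\E[Y(Y'-Y'')]-|\gam|_2^2\bigr|\lesssim Ls$.
\end{prop}

Take $n$ independent triples with $s=c\delta/L^2$ for a small enough $c$. Compute $\wh\alpha$ and $\wh\gam$ from the first point of each triple, and replace $\wh Q$ in \eqref{eq:test} by the average of $s^{-1}Y(Y'-Y'')$.

\begin{thm}\label{thm:query}
For every design in \eqref{eq:model} and every $\epsilon\in(0,1)$, this test has both error probabilities at most $1/10$ when $n\ge CL^7/\epsilon^{12}$. It makes $3n$ non-adaptive queries.
\end{thm}

We do not know whether the dependence on $p$ can be removed altogether.

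\subsection{Estimation of learnability}\label{sec:est}

For $B\ge1$, let $\Theta_B=\{(\w,\theta):|\w|_2\le B,\ |\theta|\le B\}$, and let $\Lambda(u)=\log(2\cosh u)$. The logistic loss
\begin{equation}\label{eq:loss}
\E\log\bigl(1+e^{-2Y(\w^\top\x+\theta)}\bigr)=\E\Lambda(\w^\top\x+\theta)-\w^\top\gam-\theta\alpha
\end{equation}
depends on the labels only through $m=(\alpha,\gam)$. Write $\mathcal L_m(\w,\theta)$ for the right-hand side and $\mathcal E(m)$ for its minimum over $\Theta_B$. For $m'=(\alpha',\gam')$, define
\[
\wh D(m')=|\wh\alpha-\alpha'|+|\wh\gam-\gam'|_\cR+\bigl|\wh Q-|\gam'|_2^2\bigr| .
\]

\begin{thm}\label{thm:est}
Assume \eqref{eq:model}, and let $r_n=\sqrt p/n+L^{7/2}/\sqrt n$. There is a constant $C_B$, depending only on $B$, for which the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $\widetilde m$ minimise $\wh D$ over $\R^{1+p}$ to within $1/n$. For arbitrary labels, $\E|\mathcal E(\widetilde m)-\mathcal E(m)|\le C_Br_n$.
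\item Suppose that $\E(Y\mid\x)=\tanh(\w^\top\x+\theta)$ for some $(\w,\theta)\in\Theta_B$. Among these logistic models, choose one whose moments minimise $\wh D$ to within $1/n$, and let $\wh{\opt}$ be its value of $\opt$. Then $\E|\wh{\opt}-\opt|\le C_B\sqrt{r_n}$.
\end{enumerate}
\end{thm}

For $n\le p/L^7$, the rate in (ii) is $(\sqrt p/n)^{1/2}$. This is the rate obtained by \citet{KV18} for the Gaussian design without an intercept; here it holds for all log-concave designs and for unbalanced classes, with bounded parameters. \citet{CLM24} extend moment methods for generalised linear models to designs with independent components, under conditions that spread the coefficient vector over many coordinates. Neither restriction is needed here.

\subsection{Computational cost}

The statistics $\wh\alpha$, $\wh\gam$ and $\wh Q$ are computed in $O(np)$ time. Deciding \eqref{eq:test} is a non-convex problem that involves these statistics and integrals with respect to $\mu$, but no further labels. Our results concern the number of labels, and we do not claim a polynomial running time for this step.

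\appendix
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\section{Results from the literature}

We call a law \emph{isotropic} if it has mean zero and identity covariance. Log-concavity is preserved by linear maps and by sums of independent vectors, and log-concave laws have finite moments of all orders. We also use the following results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:poin} \citep{Kla23}. There is a $\kappa=CL\ge1$ such that every log-concave law on $\R^p$ with covariance $\mbf A$ satisfies $\Var(F)\le\kappa\|\mbf A\|\,\E|\nabla F|_2^2$ for all locally Lipschitz $F$.

\item\label{F:norm} \citep{EL14}. For every isotropic log-concave $\x$ and every semi-norm $N$ on $\R^p$, we have $\E N(\x)\lesssim L\,\E N(\g)$.

\item\label{F:cov} \citep[Section~5]{KL22}. If $\x$ is isotropic, log-concave and independent of $\g$, then $\E\|\Cov(\x\mid s\x+\sqrt s\,\g)\|^2\le C$ for $s\le c/L^2$.

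\item\label{F:nck} \citep[Theorem~4.1.1]{Tro15}. For $d_1\times d_2$ matrices $\mbf B_i$ and independent standard normal $g_i$,
\[
\E\Bigl\|\sum_ig_i\mbf B_i\Bigr\|\le\sqrt{2v\log(d_1+d_2)},\qquad
v=\Bigl\|\sum_i\mbf B_i\mbf B_i^\top\Bigr\|\vee\Bigl\|\sum_i\mbf B_i^\top\mbf B_i\Bigr\| .
\]

\item\label{F:one} \citep[Section~5]{LV07}. An isotropic log-concave variable $S\in\R$ with density $q$ satisfies $q\le1$, $q(0)\ge1/8$, $\p(S\ge0)\in[1/e,1-1/e]$ and $\E(S^4)\le C$.
\end{enumerate}

The original forms of \ref{F:norm} and \ref{F:cov} have $\sqrt L\,\sup\|\E[(\mbf u^\top\x)\x\x^\top]\|_F$ in place of $L$, the supremum being over unit vectors $\mbf u$ and isotropic log-concave laws. By \ref{F:poin} applied to quadratic forms, this supremum is at most $2\sqrt\kappa$.

\section{Proofs}

\subsection{Proofs for the results in Section~\ref{sec:lower}}

\subsubsection{Proof of Theorem~\ref{thm:lb}}

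Let $\rho=C_1\epsilon$ for a large constant $C_1$, and take $\epsilon_0$ so small that $\rho\le1/4$. Draw $\w\sim\mathcal N_p(\mbf 0,\mbf I/p)$. The labels under the two priors are
\[
Y=\sign(\w^\top\x)\qquad\text{and}\qquad
Y=\sign\bigl(\sqrt{1-\rho^2}\,\w^\top\x+\rho\,p^{-1/2}|\x|_2\,\xi\bigr),
\]
where $\xi\sim\mathcal N(0,1)$ is drawn afresh for each observation. By \ref{F:poin}, $\Var(|\x|_2^2)\le4\kappa p$, and so
\begin{equation}\label{eq:shell}
\p(|\x|_2^2<p/2)\le16\kappa/p .
\end{equation}

\paragraph{Separation.}
Fix $\w$ with $0<|\w|_2\le2$; this fails with prior probability at most $2/(9p)$. By Lemma~\ref{lem:dens}, $\p(|\w^\top\x|\le\rho)\ge\rho/16$. If $|\w^\top\x|\le\rho$ and $|\x|_2^2\ge p/2$, each label has conditional probability at least $c_1=\p(\xi>\sqrt2)$ under the second prior. Every classifier therefore errs with probability at least $c_1(\rho/16-16\kappa/p)$. Since $\kappa/p\lesssim p^{-1/12}\le\epsilon$, this is at least $2\epsilon$ when $C_1$ is large.

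\paragraph{Indistinguishability.}
Let $\mbf G=\mbf X\mbf X^\top/p$, and let $\mbf N$ be its off-diagonal part. Given $\mbf X$, the labels are the signs of a centred Gaussian vector whose covariance is $\mbf G$ under the first prior and $\mbf G-\rho^2\mbf N$ under the second. Let $\mathcal A$ be the event that $\min_t|\x_t|_2^2\ge p/2$ and $\|\mbf N\|\le1/4$. On $\mathcal A$ we have $\mbf G\succeq\mbf I/4$, so the eigenvalues $e_i$ of $\rho^2\mbf G^{-1/2}\mbf N\mbf G^{-1/2}$ lie in $[-1/2,1/2]$. The Kullback--Leibler divergence of the second Gaussian law from the first is then
\[
\frac12\sum_i\{-e_i-\log(1-e_i)\}\le\frac12\sum_ie_i^2\le8\rho^4\|\mbf N\|_F^2 .
\]
By Pinsker's inequality and $\E\|\mbf N\|_F^2\le n^2/p$, the total variation distance between the two laws of the data is at most $\p(\mathcal A^c)+2\rho^2n/\sqrt p$.

To bound $\p(\mathcal A^c)$, expand $p^4\,\E\,\tr(\mbf N^4)$ over closed walks of length four. A walk through four distinct indices contributes $p$. A walk through three or two contributes $\E|\x|_2^4$ or $\E(\x_1^\top\x_2)^4$, and both are $O(p^2)$ by \ref{F:one}. Together with \eqref{eq:shell}, this gives
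\[
\p(\mathcal A^c)\lesssim\kappa n/p+n^4/p^3+n^3/p^2 .
\]
As $n\le c\sqrt p/\epsilon^2\le cp^{2/3}$, the total variation distance is at most $1/8$ for small $c$. The condition $p^{-1/12}\le\epsilon_0$ forces $p\ge2$, and so the risk is at least $1-1/8-2/(9p)\ge3/4$. \qed

\subsubsection{Proof of Theorem~\ref{thm:unknown}}

We may take $n=\lfloor p^{1-\nu}\rfloor$. Fix an integer $k\ge4/\nu$, and let $q_\circ$ be the standard normal density. Let $\chi_-$ be a smooth probability density supported in $(-2,-1)$. Let $\chi_+$ be a smooth function supported in $(1,2)$ with the same moments of orders $0,\dots,k$; a bump function times a suitable polynomial will do. With $\chi=\chi_--\chi_+$, define two densities for a pair $(S,Y)$ by
\[
q_0(u,y)=q_\circ(u)\I_{\{uy>0\}},\qquad q_1(u,y)=q_0(u,y)+\eta\chi(u)\I_{\{y=1\}} .
\]
Choose $\eta>0$ so small that $|\eta\chi|\le q_\circ/2$ and $q_\circ+\eta\chi$ is log-concave. Then $S$ is isotropic and log-concave under both densities. Under $q_0$ we have $Y=\sign(S)$, while under $q_1$ the Bayes error is $\eta$. Put $\epsilon=\eta/2$.

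Draw $\w$ uniformly from the unit sphere and set $\x=S\w+(\mbf I-\w\w^\top)\g$. Given $\w$, this is a law in \eqref{eq:model} that satisfies the hypothesis under $q_0$ and has $\opt\ge2\epsilon$ under $q_1$. Let $\mathsf Q$ be the law of a standard normal vector and an independent fair sign. The densities $\ell_{0,\w},\ell_{1,\w}$ of one observation with respect to $\mathsf Q$ are at most $3$, and
\[
(\ell_{1,\w}-\ell_{0,\w})(\x,y)=2\eta\,(\chi/q_\circ)(\w^\top\x)\,\I_{\{y=1\}} .
\]

Replace $q_0$ by $q_1$ one observation at a time. In one such step, condition on the other $n-1$ observations, and let $\w'$ be an independent draw from the resulting posterior of $\w$. The conditional densities of the remaining observation differ by the posterior mean of $\ell_{1,\w}-\ell_{0,\w}$. The Hermite coefficients of $\chi/q_\circ$ vanish up to degree $k$. By Mehler's formula, the squared $L^2(\mathsf Q)$ norm of this difference is at most a constant times the posterior mean of $|\w^\top\w'|^{k+1}$. The step therefore changes the law of the data by at most $C(\E|\w^\top\w'|^{k+1})^{1/2}$ in total variation.

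The joint law of $\w$ and the $n-1$ observations has density at most $3^n$ with respect to a law under which they are independent. Since $\w'$ is generated from these observations, concentration on the sphere gives
\[
\p\bigl(|\w^\top\w'|>2\sqrt{n/p}\bigr)\le3^n\cdot2e^{-2n}.
\]
The $n$ steps together thus contribute at most $Cn\{(4n/p)^{(k+1)/4}+(3/e^2)^{n/2}\}$, which tends to zero because $\nu k\ge4$. \qed

\subsubsection{Proof of Remark~\ref{rem:det}}\label{app:det}

Let $f(\x)=\E(Y\mid\x)$ be drawn from one of the priors above. Partition $\R^p$ into cubes of side $1/j$, and attach an independent uniform variable $U_K\in(-1,1)$ to each cube $K$. Put $f_j(\x)=\sign(f(\x)-U_K)$ for $\x\in K$. If $f$ is a halfspace, then $f_j=f$. If $\x_1,\dots,\x_n$ fall into distinct cubes, the labels $f_j(\x_t)$ have the same joint law as the $Y_t$, and this event has probability tending to one as $j\to\infty$.

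For fixed $h$, the variable $\int f_jh\,d\mu$ has mean $\int fh\,d\mu$ and variance at most $\max_K\mu(K)\to0$. The class $\mathcal H$ has finite VC dimension and so is totally bounded in $L^1(\mu)$. Hence the value of $\opt$ for $f_j$ converges in probability to that for $f$, which is at least $2\epsilon$ under the alternatives used above. \qed

\subsubsection{Supporting lemma}

\begin{lem}\label{lem:dens}
Let $S\in\R$ be isotropic with log-concave density $q$, and let $\pi(u)=\min\{\p(S\le u),\p(S\ge u)\}$. If $\pi(u)>0$, then
\[
q(u')\le q(u)\exp\{|u'-u|\,q(u)/\pi(u)\}\quad\text{for all }u' .
\]
In particular, $q\ge1/16$ on $[-1/8,1/8]$.
\end{lem}

\begin{proof}
The point $u$ is interior to the support, so there is a $\beta$ with $q(u')\le q(u)e^{\beta(u'-u)}$ for all $u'$. Integrating over the half-line on which the exponential decays gives $|\beta|\le q(u)/\pi(u)$. For $|u|\le1/8$, \ref{F:one} gives $\pi(u)\ge1/e-1/8$, and hence $1/8\le q(0)\le2q(u)$.
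\end{proof}

\subsection{Proofs for the results in Section~\ref{sec:upper}}

\subsubsection{Proof of Theorem~\ref{thm:width}}

\paragraph{Step 0: smoothing.}
For $\varrho\in(0,1)$, the vector $\sqrt{1-\varrho}\,\x+\sqrt\varrho\,\g$ is isotropic. Its density is $e^{-V}$ with $V$ smooth and $\mbf 0\preceq\nabla^2V\preceq\varrho^{-1}\mbf I$. For each fixed $(\w,\phi)$, its residual converges to $\mbf r(\w,\phi)$ as $\varrho\to0$. By Fatou's lemma, it is enough to prove the first claim for densities of this form.

\paragraph{Step 1: a bounded Stein kernel.}
Let $(P_s)_{s\ge0}$ be the semigroup of the diffusion with generator $\Delta-\nabla V^\top\nabla$, which is reversible with respect to $\mu$ \citep{BGL14}. Let $\mbf m_s:\R^p\to\R^p$ be the result of applying $P_s$ to the coordinate functions. As $V$ is convex, the distance between two copies of the diffusion driven by the same Brownian motion does not increase. Hence $\mbf m_s$ is $1$-Lipschitz.

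Put $T=\kappa L$ and, with $D$ denoting the Jacobian matrix, define
\[
\bm\tau=\int_0^TD\mbf m_s(\x)\,ds,\qquad \z=\x-\mbf m_T(\x).
\]
Then $\|\bm\tau\|\le T$ and $\|D\z\|\le2$. Integration by parts gives $-\frac{d}{ds}\E[F\mbf m_s]=\E[D\mbf m_s\nabla F]$. Therefore
\begin{equation}\label{eq:stein}
\E[F\z]=\E[\bm\tau\nabla F]
\end{equation}
for all $F\in C^1$ with $F$ and $\nabla F$ in $L^2(\mu)$. By \ref{F:poin}, $P_T$ contracts centred functions in $L^2(\mu)$ by the factor $e^{-T/\kappa}\le1/p$. Thus, for all $\mbf v\in\R^p$,
\begin{equation}\label{eq:decay}
\|\mbf v^\top\mbf m_T\|_2\le|\mbf v|_2/p,\qquad \|\mbf v^\top\z\|_2\le2|\mbf v|_2 .
\end{equation}

\paragraph{Step 2: a bilinear representation.}
Let $\mathcal U$ be the Hilbert space obtained by completing the centred Lipschitz $C^1$ functions on $\R^p$ in the norm $\|u\|_{\mathcal U}^2=\E(u^2)+\E|\nabla u|_2^2$.

Take $|\w|_2\le1$ and $\|\phi''\|_\infty\le1$. By isotropy, adding an affine function to $\phi$ does not change $\mbf r(\w,\phi)$. We may therefore assume that $F=\phi(\w^\top\x)$ and $u=\phi'(\w^\top\x)$ are both centred. Since $\phi'$ is $1$-Lipschitz, $\E(u^2)\le\Var(\w^\top\x)\le1$ and $|\nabla u|_2\le1$. Hence $\|u\|_{\mathcal U}\le\sqrt2$, and $\|F\|_2\le\sqrt\kappa$ by \ref{F:poin}. From \eqref{eq:stein} and \eqref{eq:decay},
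\begin{equation}\label{eq:bilinear}
\mbf r(\w,\phi)=\E[u\bm\tau]\,\w+\E[F\mbf m_T],\qquad |\E[F\mbf m_T]|_2\le\sqrt\kappa/p .
\end{equation}
Define $\mbf B_i:\mathcal U\to\R^p$ by $\mbf B_iu=\E[u\,\bm\tau^\top\mbf e_i]$, where $\mbf e_1,\dots,\mbf e_p$ is the standard basis. Then $\g^\top\E[u\bm\tau]\w=\w^\top\sum_ig_i\mbf B_iu$, and \eqref{eq:bilinear} gives
\begin{equation}\label{eq:series}
\E|\g|_\cR\le\sqrt2\;\E\Bigl\|\sum_ig_i\mbf B_i\Bigr\|+\sqrt{\kappa/p}.
\end{equation}
The ranges of the adjoints $\mbf B_i^*$ span a subspace of $\mathcal U$ of dimension at most $p^2$, and every $\mbf B_i$ vanishes on its orthogonal complement. We may thus regard the $\mbf B_i$ as $p\times p^2$ matrices.

\paragraph{Step 3: the two variances.}
Since $\w^\top\mbf B_iu=\E[u\,\mbf e_i^\top\bm\tau\w]$ and $\|u\|_2\le\|u\|_{\mathcal U}$, we have
\begin{equation}\label{eq:var1}
\sum_i\|\mbf B_i^*\w\|_{\mathcal U}^2\le\sum_i\E(\mbf e_i^\top\bm\tau\w)^2=\E|\bm\tau\w|_2^2\le T^2|\w|_2^2 .
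\end{equation}
Next, $\sum_i|\mbf B_iu|_2^2=\|\E[u\bm\tau]\|_F^2$. Let $u$ be centred, Lipschitz and $C^1$. Applying \eqref{eq:stein} to $F=ux_j$ for each $j$ gives
\[
\E[u\bm\tau]=\E[u\,\z\x^\top]-\E[(\bm\tau\nabla u)\x^\top].
\]
The coordinates of $\x$ are orthonormal in $L^2(\mu)$. By Bessel's inequality, applied row by row,
\[
\|\E[(\bm\tau\nabla u)\x^\top]\|_F^2\le\E|\bm\tau\nabla u|_2^2\le T^2\|u\|_{\mathcal U}^2 .
\]
For any matrix $\mbf A$, the Frobenius inner product of $\mbf A$ with $\E[u\,\z\x^\top]$ is $\Cov(u,\z^\top\mbf A\x)$. By \ref{F:poin} and \eqref{eq:decay},
\[
\Var(\z^\top\mbf A\x)\le\kappa\,\E\bigl|(D\z)^\top\mbf A\x+\mbf A^\top\z\bigr|_2^2\le16\kappa\|\mbf A\|_F^2 .
\]
Thus $\|\E[u\,\z\x^\top]\|_F\le4\sqrt\kappa\,\|u\|_2$. As $\sqrt\kappa\le T$, we conclude that
\begin{equation}\label{eq:var2}
\sum_i|\mbf B_iu|_2^2\le25T^2\|u\|_{\mathcal U}^2 ,
\end{equation}
and this extends to all of $\mathcal U$ by continuity. By \eqref{eq:var1} and \eqref{eq:var2}, \ref{F:nck} applies with $v\le25T^2$. Then \eqref{eq:series} yields $\E|\g|_\cR\lesssim T\sqrt L\lesssim L^{5/2}$.

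\paragraph{Step 4: the sample covariance.}
We return to a general $\mu$. Let $\xi_t$ be independent fair signs. By symmetrisation, $Y_t\in\{-1,1\}$, and desymmetrisation for the centred vectors $\x_t$,
\[
\E|\wh\gam-\gam|_\cR\le\frac2n\E\Bigl|\sum_t\xi_tY_t\x_t\Bigr|_\cR
=\frac2n\E\Bigl|\sum_t\xi_t\x_t\Bigr|_\cR\le\frac4n\E\Bigl|\sum_t\x_t\Bigr|_\cR .
\]
The vector $n^{-1/2}\sum_t\x_t$ is isotropic and log-concave. By \ref{F:norm} and the first claim, the right-hand side is at most $CL^{7/2}/\sqrt n$. \qed

\subsubsection{Proof of Lemma~\ref{lem:inv}}

For $s\in[0,1]$, put $\w_s=\w+s(\w'-\w)$ and $v_s=|\w|_2^2-|\w_s|_2^2$. Then $v_s\ge0$ and $v_0=v_1=0$. With an independent $\xi\sim\mathcal N(0,1)$, let $Z_s=\w_s^\top\x+\sqrt{v_s}\,\xi$ and $\phi_s(u)=\E\,b'(u+\sqrt{v_s}\,\xi)$. Since $dv_s/ds=-2(\w'-\w)^\top\w_s$, the heat equation gives
\[
\frac d{ds}\E\,b(Z_s)=(\w'-\w)^\top\bigl\{\E[b'(Z_s)\x]-\E[b''(Z_s)]\w_s\bigr\}=(\w'-\w)^\top\mbf r(\w_s,\phi_s).
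\]
Here $\|\phi_s''\|_\infty\le\|b'''\|_\infty$ and $|\w_s|_2\le|\w|_2$. Apply \eqref{eq:scale} and integrate over $s$. \qed

\subsubsection{Proof of Proposition~\ref{prop:rigid}}

If $h$ takes one of the two values with probability less than $\sqrt\delta$, a constant classifier has error $(1-|\alpha|)/2\le\sqrt\delta+\delta^3/2$, and we are done. Otherwise, write $h=\sign(S-\theta)$ with $S=\w^\top\x$ and $|\w|_2=1$. In the notation of Lemma~\ref{lem:dens}, $\pi(\theta)\ge\sqrt\delta$. Chebyshev's inequality gives $|\theta|\le\delta^{-1/4}$. Put
\[
q_\theta=q(\theta)\in(0,1],\qquad \sigma=\sqrt\delta/q_\theta\ge\sqrt\delta .
\]
For $|u-\theta|\le\delta$ we have $\pi(u)\ge\sqrt\delta-\delta\ge\delta$. Lemma~\ref{lem:dens}, applied at such $u$ and then at $\theta$, shows that
\begin{equation}\label{eq:local}
\min_{|u-\theta|\le\delta}q(u)\ge q_\theta/e,\qquad \p(|S-\theta|\le2\sigma)\le4e^2\sqrt\delta .
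\end{equation}

\paragraph{Step 1: the new normal vector.}
Fix an odd, non-decreasing $\phi_0\in C^2$ that equals $\sign(u)$ for $|u|\ge1$, and let $\phi(u)=\phi_0((u-\theta)/\delta)$. Then
\[
\gam_h=a\w+\mbf r(\w,\phi)+\E[\{h(\x)-\phi(S)\}\x],\qquad a=\E\phi'(S)\ge2q_\theta/e .
\]
By Bessel's inequality and $q\le1$, the last vector has norm at most $\sqrt{2\delta}$. With $\dd=\gam-\gam_h$, the bound \eqref{eq:scale} gives
\[
|\dd^\top(\gam_h-a\w)|\le C\delta^{-2}\cdot\delta^3+\sqrt{2\delta}\,|\dd|_2\lesssim\delta\vee|\dd|_2^2 .
\]
Lemma~\ref{lem:reflect} now provides a unit vector $\w'$ with
\begin{equation}\label{eq:wprime}
|\w'-\w|_\cR\lesssim\delta^3/q_\theta,\qquad |\w'^\top\gam-\w^\top\gam_h|\lesssim\delta/q_\theta .
\end{equation}

\paragraph{Step 2: its classification error.}
Let $S'=\w'^\top\x$ and $h'=\sign(S'-\theta)$. Let $b_0$ be the convolution of $u\mapsto|u|\vee1$ with a smooth even probability density on $[-1,1]$. By convexity, $b_0(u)\ge|u|\vee1$ everywhere, $b_0(u)=|u|$ for $|u|\ge2$, and $b_0\le2$ on $[-2,2]$. Put $b(u)=\sigma b_0((u-\theta)/\sigma)$. Then $\|b'''\|_\infty\lesssim\sigma^{-2}$ and
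\[
\sigma\,\I_{\{Y\ne h'(\x)\}}\le b(S')-Y(S'-\theta).
\]
By Lemma~\ref{lem:inv}, \eqref{eq:local} and \eqref{eq:wprime},
\[
\E\,b(S')\le\E|S-\theta|+C\sigma\sqrt\delta+\frac{C\delta^3}{q_\theta\sigma^2}.
\]
Moreover, $\E|S-\theta|=\w^\top\gam_h-\theta\alpha_h$ and $\E[Y(S'-\theta)]=\w'^\top\gam-\theta\alpha$. Combining these facts,
\[
\p\{Y\ne h'(\x)\}\lesssim\sqrt\delta+\frac{\delta^3}{q_\theta\sigma^3}+\frac{\delta}{q_\theta\sigma}+\frac{|\theta|\delta^3}{\sigma}\lesssim\sqrt\delta ,
\]
where we used $q_\theta\sigma=\sqrt\delta$, $\sigma\ge\sqrt\delta$ and $|\theta|\le\delta^{-1/4}$. \qed

\subsubsection{Proof of Theorem~\ref{thm:test}}

Consider the event
\begin{equation}\label{eq:good}
|\wh\alpha-\alpha|\vee|\wh\gam-\gam|_\cR<\delta^3/2,\qquad \bigl|\wh Q-|\gam|_2^2\bigr|<\delta/2 .
\end{equation}
By Theorem~\ref{thm:width}, \eqref{eq:Q}, $\Var(\wh\alpha)\le1/n$ and Markov's inequality, it has probability at least $9/10$ once $n\ge C(\sqrt p/\delta+L^7/\delta^6)$. Suppose that it occurs. If $Y=h(\x)$, then this $h$ satisfies \eqref{eq:test}. Conversely, if some $h$ satisfies \eqref{eq:test}, then the triangle inequality and Proposition~\ref{prop:rigid} give $\opt\le C_*\sqrt\delta=\epsilon/2$. \qed

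\subsubsection{Supporting lemma}

\begin{lem}\label{lem:reflect}
Let $\gam_0,\gam_1,\w\in\R^p$, $\dd=\gam_1-\gam_0$ and $a,\delta,K>0$. Suppose that
\[
\bigl||\gam_1|_2^2-|\gam_0|_2^2\bigr|\le\delta,\qquad |\dd^\top(\gam_0-a\w)|\le K(\delta\vee|\dd|_2^2).
\]
Then there is a $\lambda$ with $|\lambda|\le2(K+1)/a$ such that $\w'=\w+\lambda\dd$ satisfies
\[
|\w'|_2=|\w|_2,\qquad |\w'^\top\gam_1-\w^\top\gam_0|\le(K+1)\delta/a .
\]
\end{lem}

\begin{proof}
From $2\dd^\top\gam_0=|\gam_1|_2^2-|\gam_0|_2^2-|\dd|_2^2$ we obtain $a|\dd^\top\w|\le(K+1)(\delta\vee|\dd|_2^2)$. If $|\dd|_2^2\le\delta$, take $\lambda=0$. Otherwise take $\lambda=-2\dd^\top\w/|\dd|_2^2$. Then $\w'$ is a reflection of $\w$, the bound on $\lambda$ holds, and
\[
\w'^\top\gam_1-\w^\top\gam_0=\lambda\Bigl(\dd^\top\gam_1-\frac{|\dd|_2^2}2\Bigr)=\frac\lambda2\bigl(|\gam_1|_2^2-|\gam_0|_2^2\bigr).\qedhere
\]
\end{proof}

\subsection{Proofs for the results in Section~\ref{sec:further}}

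\subsubsection{Proof of Proposition~\ref{prop:pair}}

Let $f(\x)=\E(Y\mid\x)$, and let $\mbf y_s$ be the sum of $s\x$ and an independent standard Brownian motion at time $s$. We use the subscript $s$ for moments conditional on $\mbf y_s$, which is sufficient for the path up to time $s$. Put
\[
M_s=\E_s(f),\quad \mbf a_s=\E_s(\x),\quad \mbf A_s=\Cov_s(\x),\quad \gam_s=\Cov_s(\x,f),
\]
and $\mbf H_s=\E_s[(f-M_s)(\x-\mbf a_s)(\x-\mbf a_s)^\top]$. Then $\gam_0=\gam$ and $\E[Y(Y'-Y'')]=\Var(M_s)$.

The filtering equation underlying stochastic localisation \citep{Eld13,KL22} states that $d\,\E_s(F)=\Cov_s(\x,F)^\top d\mbf W_s$ for $F$ of polynomial growth, where $\mbf W$ is a standard Brownian motion. Applying it to $f$, $\x$ and $f\x$, and using It\^o's product rule, we get
\[
dM_s=\gam_s^\top d\mbf W_s,\qquad d\gam_s=\mbf H_s\,d\mbf W_s-\mbf A_s\gam_s\,ds .
\]
Every entry of these processes is a polynomial in conditional expectations of variables with finite moments of all orders. The stochastic integrals are therefore martingales, and
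\[
\Var(M_s)=\int_0^s\E|\gam_u|_2^2\,du,\qquad
\E|\gam_s|_2^2=|\gam|_2^2+\int_0^s\E\bigl(\|\mbf H_u\|_F^2-2\gam_u^\top\mbf A_u\gam_u\bigr)du .
\]
Since $|f|\le1$, the Cauchy--Schwarz inequality gives $|\gam_s|_2^2\le\|\mbf A_s\|$. The conditional law of $\x$ is log-concave. For symmetric $\mbf B$, \ref{F:poin} therefore gives
\[
\tr(\mbf B\mbf H_s)^2\le\Var_s\bigl((\x-\mbf a_s)^\top\mbf B(\x-\mbf a_s)\bigr)\le4\kappa\|\mbf A_s\|^2\|\mbf B\|_F^2 ,
\]
so that $\|\mbf H_s\|_F^2\le4\kappa\|\mbf A_s\|^2$. By \ref{F:cov}, $\bigl|\E|\gam_s|_2^2-|\gam|_2^2\bigr|\lesssim Ls$ for $s\le c/L^2$. Integrating this bound proves the claim. \qed

\subsubsection{Proof of Theorem~\ref{thm:query}}

For small $c$, Proposition~\ref{prop:pair} shows that the new $\wh Q$ has bias at most $\delta/4$. Its variance is at most $4/(ns^2)\lesssim L^4/(n\delta^2)$. Hence \eqref{eq:good} has probability at least $9/10$ once $n\ge C(L^4/\delta^4+L^7/\delta^6)$. The rest of the proof of Theorem~\ref{thm:test} is unchanged. \qed

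\subsubsection{Proof of Theorem~\ref{thm:est}}

For $m_i=(\alpha_i,\gam_i)$, $i=0,1$, let
\[
D(m_0,m_1)=|\alpha_0-\alpha_1|+|\gam_0-\gam_1|_\cR+\bigl||\gam_0|_2^2-|\gam_1|_2^2\bigr| .
\]
In both parts, the selected moments satisfy $D(\widetilde m,m)\le2\wh D(m)+1/n$. Also $\E\wh D(m)\lesssim r_n$ by Theorem~\ref{thm:width} and \eqref{eq:Q}. It is thus enough to show that, whenever $D(m_0,m_1)\le\delta$ with $\delta>0$, the targets differ by at most $C_B\delta$ in (i) and $C_B\sqrt\delta$ in (ii).

\paragraph{Part (i).}
Let $(\w,\theta)$ minimise $\mathcal L_{m_0}$ over $\Theta_B$, and put $\phi=\Lambda'(\cdot+\theta)$, so that $\|\phi''\|_\infty\le1$. The optimality condition in $\w$ reads $\gam_0=\E[\phi(\w^\top\x)\x]+\zeta\w$ for some $\zeta\ge0$. By \eqref{eq:res} and Chebyshev's inequality,
\[
\gam_0=a\w+\mbf r(\w,\phi),\qquad a\ge\E\Lambda''(\w^\top\x+\theta)\ge\tfrac34\Lambda''(3B)>0 .
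\]
By \eqref{eq:scale}, Lemma~\ref{lem:reflect} applies with $K=B^2$. It gives a vector $\w'$ with
\begin{equation}\label{eq:wprime2}
|\w'|_2=|\w|_2,\qquad |\w'-\w|_\cR\le C_B\delta,\qquad |\w'^\top\gam_1-\w^\top\gam_0|\le C_B\delta .
\end{equation}
Lemma~\ref{lem:inv} and \eqref{eq:loss} now yield
\begin{equation}\label{eq:near}
\mathcal E(m_1)\le\mathcal L_{m_1}(\w',\theta)\le\mathcal E(m_0)+C_B\delta .
\end{equation}
Exchanging $m_0$ and $m_1$ proves (i).

\paragraph{Part (ii).}
Let $m_0$ and $m_1$ be the moments of the logistic models with parameters $(\w,\theta)$ and $(\w_1,\theta_1)$. These parameters minimise $\mathcal L_{m_0}$ and $\mathcal L_{m_1}$, respectively. Let $\w'$ be as above.

For a unit vector $(\mbf u,u_0)$, the variable $U=\mbf u^\top\x+u_0$ has $\E(U^2)=1$ and $\E(U^4)\le C$. Hence $\E[U^2\I_{\{|\mbf v^\top\x|\le C'B\}}]\ge1/2$ for all $|\mbf v|_2\le B$ and a large constant $C'$. It follows that the Hessian of $\mathcal L_{m_1}$ on $\Theta_B$ is at least $\frac12\Lambda''(C'B+B)\mbf I$. By \eqref{eq:near} and (i), $\mathcal L_{m_1}(\w',\theta)\le\mathcal E(m_1)+C_B\delta$, and therefore
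\begin{equation}\label{eq:par}
|\w'-\w_1|_2+|\theta-\theta_1|\le C_B\sqrt\delta .
\end{equation}

In the logistic model, $\opt=\{1-\E\,J(\w^\top\x+\theta)\}/2$ with $J=|\tanh|$, which is $1$-Lipschitz. In view of \eqref{eq:par}, it remains to compare $(\w,\theta)$ with $(\w',\theta)$, and we may assume $\w\ne\mbf 0$. Let $J_\sigma$ be the convolution of $J$ with a fixed smooth even density rescaled to $[-\sigma,\sigma]$. Then
\[
\|J_\sigma'''\|_\infty\lesssim\sigma^{-2},\qquad |J_\sigma(u)-J(u)|\le\sigma^2+\sigma\I_{\{|u|\le\sigma\}} .
\]
The densities of $\w^\top\x$ and $\w'^\top\x$ are at most $1/|\w|_2$ by \ref{F:one}. Lemma~\ref{lem:inv} and \eqref{eq:wprime2} thus give
\[
\bigl|\E\,J(\w'^\top\x+\theta)-\E\,J(\w^\top\x+\theta)\bigr|\le C_B\Bigl(\frac{\sigma^2}{|\w|_2}+\frac{|\w|_2^2\,\delta}{\sigma^2}\Bigr).
\]
The choice $\sigma^2=|\w|_2\sqrt\delta$ bounds the right-hand side by $C_B\sqrt\delta$. \qed

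\end{document}
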